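\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,indentfirst}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{A disproof of Sudakov's conjecture on books versus cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B_n$ be the book formed by $n$ triangles on a common edge. In 1996, Li and Rousseau proved that the Ramsey number $r(K_n,B_n)$ is at least of order $n^3/\ln^2 n$, which is the bound given by a random graph. Sudakov (2005) proved the upper bound $O(n^3/\ln^{3/2}n)$ and conjectured that the random bound has the correct order of magnitude.

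We disprove this conjecture. For every constant $C$, we show that $r(K_n,B_n)>Cn^3/\ln^2 n$ for infinitely many $n$. The construction overlays random blow-ups of an algebraic graph along a binary tree, and then covers the neighborhoods by many small, nearly complete graphs.
\end{abstract}

\section{Introduction}

Given graphs $H_1$ and $H_2$, we write $r(H_1,H_2)$ for the least $N$ such that every graph on $N$ vertices contains $H_1$ or has a complement containing $H_2$. The book $B_n$ consists of $n$ triangles sharing one edge. Thus $r(K_n,B_n)>N$ exactly when some $N$-vertex graph has no independent set of size $n$ and has each of its edges in fewer than $n$ triangles.

Large books are well understood against a fixed clique. Nikiforov and Rousseau \cite{nr} proved that they are Ramsey good, and Fox, He and Wigderson \cite{fhw} gave a proof without the regularity lemma. Fan and Lin \cite{fl} showed how goodness fails against complete multipartite graphs. Much less is known when the clique grows with the book.

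\begin{theorem}[Li and Rousseau \cite{lr}]\label{t-lr}
There are constants $c_1,c_2>0$ such that $c_1n^3/\ln^2n\le r(K_n,B_n)\le c_2n^3/\ln n$ for all large $n$.
\end{theorem}

The lower bound is attained by a random graph of density of order $\ln n/n$. The upper bound was improved by dependent random choice; see also \cite[Theorem 9.4]{fs}.

\begin{theorem}[Sudakov \cite{sud}]\label{t-sud}
$r(K_n,B_n)=O(n^3/\ln^{3/2}n)$.
\end{theorem}

The following conjecture, which Fan and Lin recall at the end of \cite{fl}, says that the random graph is optimal up to a constant factor.

\begin{conjecture}[Sudakov \cite{sud}]\label{conj}
$r(K_n,B_n)=\Theta(n^3/\ln^2n)$.
\end{conjecture}

In this paper we show that Conjecture \ref{conj} is false. To our knowledge, this is the first improvement of the lower bound in Theorem \ref{t-lr} by an unbounded factor.

\begin{theorem}\label{main}
For every $C>0$, there are infinitely many $n$ such that
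$$r(K_n,B_n)>\frac{Cn^3}{\ln^2n}.$$
\end{theorem}

In a $K_4$-free graph, the common neighbors of an edge form an independent set, so $r(K_n,K_4)\le r(K_n,B_n)$. Ajtai, Koml\'os and Szemer\'edi \cite{aks} proved that $r(K_n,K_4)=O(n^3/\ln^2n)$. After the work of Mattheus and Verstraete \cite{mv}, the recent preprints \cite{chen,lz} show that the exponent $2$ in this bound is sharp. Conjecture \ref{conj} would have extended the bound of \cite{aks} to books. Instead, we have the following.

\begin{corollary}
The ratio $r(K_n,B_n)/r(K_n,K_4)$ is unbounded.
\end{corollary}

Section \ref{over} explains the construction informally. Section \ref{pre} contains the probabilistic tools and the algebraic base graph. We define our graph in Section \ref{con}, bound its books in Section \ref{books}, and complete the proof of Theorem \ref{main} in Section \ref{ind}. Some open problems appear in Section \ref{clu}.

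\section{An overview of the construction}\label{over}

Suppose that a graph on $Cn^3/\ln^2n$ vertices has density about $\ln n/n$. On average, two vertices then have about $Cn$ common neighbors, whereas adjacent vertices must have fewer than $n$. Hence the neighborhoods are sparser than the whole graph by a factor of about $C$. If they looked random, they would contain independent sets of size about $Cn$. We therefore need a graph with few triangles whose neighborhoods are far from random.

\medskip
1. We split the vertices into $2^h$ parts, indexed by the leaves of a binary tree. The edges between parts come from random blow-ups of a base graph, with independent blow-ups on different levels of the tree. The overlay of random copies goes back to Alon and R\"odl \cite{ar}. Blow-ups were used for $r(K_3,K_n)$ by Campos, Jenssen, Michelen and Sahasrabudhe \cite{cjms}, and Hefty, Horn, King and Pfender \cite{hhkp} overlaid two of them and deleted edges to destroy triangles. In our version, every vertex uses a random bit to accept or refuse each neighboring class of a blow-up. For most edges, we require that the two ends make opposite choices on all classes they share. A random graph of this kind inside each part, together with the edges between parts, destroys all large independent sets that are not concentrated on the neighborhoods of classes, which we call stars.

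\medskip
2. We divide each star into cells. Each cell is partitioned at random into small boxes, this is repeated many times, and two vertices of a box are joined if they share no other star. Suppose that at most a $\gamma$-fraction of the pairs of a set share a second star. Then the boxes destroy this set with about $\ln(1/\gamma)$ times fewer edges than a random graph would need. This is where we gain over the random bound. The remaining sets are destroyed by dense random edges on the rare pairs that share a second star. The base graph must therefore have a large average codegree, although most pairs in a cell share no second star.

\medskip
3. A few sets of size $n(\ln n)^{O(1)}$, such as unions of a few classes, need separate treatment. We destroy them by a very sparse random graph, using nearly antipodal points of a cube as in the construction of Bollob\'as and Erd\H{o}s \cite{be}.

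\section{Preliminaries}\label{pre}

We omit floors and ceilings where they do not matter. An event holds \emph{whp} if its probability tends to one.

\subsection{Probabilistic tools}

The first three lemmas are standard.

\begin{lemma}[Chernoff, see {\cite[Section 2.1]{jlr}}]\label{chern}
Let $X$ be a sum of independent indicator variables, or a hypergeometric variable, with $\E X\le\mu$. For $t>0$,
$$\Pr(|X-\E X|\ge t)\le2e^{-t^2/(2\mu+t)}\quad\text{and}\quad\Pr(X\ge t)\le(e\mu/t)^t.$$
\end{lemma}

\begin{lemma}[McDiarmid \cite{mc}]\label{mcd}
Let $X$ be a function of independent variables, and suppose that changing the $i$th variable changes $X$ by at most $c_i$. Then each of $\Pr(X\ge\E X+t)$ and $\Pr(X\le\E X-t)$ is at most $\exp(-2t^2/\sum c_i^2)$.
\end{lemma}

\begin{lemma}[Weil, see {\cite[Theorem 5.38]{ln}}]\label{weil}
If $\psi$ is a nontrivial additive character of $\F_q$ and $d$ is coprime to $q$, then $|\sum_{w\in\F_q}\psi(w^d)|\le(d-1)\sqrt q$.
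\end{lemma}

The next lemma is the source of our gain.

\begin{lemma}\label{box}
Let $F$ be a graph on $m$ vertices with maximum degree at most $\gamma m$, where $\gamma\le1/2$. Put the vertices independently and uniformly into $m/2$ boxes. The probability that every box induces a clique in $F$ is at most $(8\gamma)^{m/2}$.
\end{lemma}
\begin{proof}
Choose the set $A$ of first vertices of the nonempty boxes, in at most $2^m$ ways, and condition on their distinct boxes. Each of the $m'\ge m/2$ other vertices must enter the box of one of its neighbors in $A$. The probabilities of these independent events sum to at most $|A|\gamma m/(m/2)\le\gamma m$. Their product is thus at most $(\gamma m/m')^{m'}\le(2\gamma)^{m/2}$.
\end{proof}

Let $\xi(x,s)$ be independent uniform bits, indexed by vertices $x$ and symbols $s$. A pair $xy$ is \emph{opposite on} a set $S$ if $\xi(x,s)\ne\xi(y,s)$ for all $s\in S$.

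\begin{lemma}\label{bits}
Let $W$ be a set of pairs, and let each $e\in W$ be given a set $S_e$ of at most $b$ symbols, where $b\ge1$. Suppose that for all $x$ and $s$, at most $\Delta$ pairs $e\ni x$ have $s\in S_e$. Let $W^*$ be the set of $e\in W$ that are opposite on $S_e$. With probability at least $1-\exp(-|W|/(4^{b+1}b\Delta))$, we have
$$\sum_{e\in W^*}2^{|S_e|}\ge|W|/2,\quad\text{and hence}\quad|W^*|\ge2^{-b-1}|W|.$$
\end{lemma}
\begin{proof}
The sum has mean $|W|$. Let $n_{x,s}$ count the pairs $e\ni x$ with $s\in S_e$. Changing $\xi(x,s)$ changes the sum by at most $2^bn_{x,s}$, and $\sum n_{x,s}^2\le2b\Delta|W|$. Now apply Lemma \ref{mcd}.
\end{proof}

\subsection{The base graph}

We start with a set that has few sums, but splits into pieces within which most sums are unique. For a subset $R$ of a field of characteristic two, call $(a,a')\in R^2$ \emph{simple} if $a\ne a'$ and the only pairs in $R^2$ with sum $a+a'$ are $(a,a')$ and $(a',a)$.

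\begin{lemma}\label{labels}
For every $\delta>0$ and all large $J$, there are a power of two $g$ and a set $R\subseteq\F_g\setminus\{0\}$, partitioned into sets $R_1,\dots,R_J$ of equal size, such that the following hold.

\smallskip
(i) $g\le\delta|R|^2$ and $|R+R|\le\delta g$.

(ii) For each $a\in R_j$, the pair $(a,a')$ is simple for all but at most $\delta|R_j|$ elements $a'\in R_j$.
\end{lemma}
\begin{proof}
Let $t$ be a prime with $2J\le t\le4J$. Take an $\F_2$-space with basis vectors $b_{c,i}$, for $c\in\F_t^2$ and $i\in[t]$, and $b_l$, for each of the $t^2$ non-vertical lines $l$ of $\F_t^2$. Put
$$Z_l=b_l+\mathrm{span}\{b_{c,i}:c\in l,\ i\in[t]\},\qquad Z=\bigcup_lZ_l.$$
Each $Z_l$ has size $E=2^{t^2}$, and $|Z|=t^2E$. If $l$ and $l'$ have different slopes, then they meet, so $|Z_l+Z_{l'}|=2^{-t}E^2$. Hence $|Z+Z|\le t^3E^2+t^42^{-t}E^2\le2|Z|^2/t$. If $a$ and $a'$ come from distinct parallel lines, then $a+a'$ determines the subset $\{a,a'\}$ of $Z$.

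Choose a power of two $g$ with $|Z|^2/\sqrt t\le g<2|Z|^2/\sqrt t$, and let $\Phi$ be a uniformly random $\F_2$-linear map from our space to $\F_g$. Call a pair $a,a'\in Z$ of the same slope \emph{spoiled} if they come from the same line, or if $\Phi(a+a')=\Phi(z)$ for some other $z\in Z+Z$. For fixed $a$, the expected fraction of spoiled partners is at most $1/t+|Z+Z|/g\le3/\sqrt t$. Discard $a$ if this fraction exceeds $t^{-1/4}$, or if another element of $Z$ has the same image. This has probability at most $3t^{-1/4}+|Z|/g\le1/4$.

For some $\Phi$, therefore, at least $J$ slopes keep at least half of their $tE$ elements. Let $R_1,\dots,R_J$ be the images of $tE/2$ kept elements from each of $J$ such slopes. Then $|R|\ge|Z|/8$, and (i) and (ii) hold for large $J$. A translation makes $0\notin R$ without changing any sum.
\end{proof}

For distinct vertices $x,y$ of an edge-colored graph, let $d(x,y)$ be the number of their common neighbors and put $\bar d(x,y)=\min\{d(x,y),1\}$. Let $c(x,y)$ count the common neighbors $u$ for which $xu$ and $yu$ have the same color. Put $c^*(x,y)=c(x,y)$ if $d(x,y)\ge2$, and $c^*(x,y)=0$ otherwise. All these functions are taken to be zero when $x=y$.

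\begin{lemma}\label{base}
Let $\lambda\ge1$ and $\eta>0$. For every large $J$, there are a constant $k\ge6$ and a sequence of graphs $\Gamma$, with edges colored by $[J]$, such that the following hold. Here $\Omega=V(\Gamma)$, $L=|\Omega|\to\infty$, and $p=p(\Gamma)$ satisfies $L(Jp)^2\to\lambda$.

\smallskip
(i) Every vertex has $(1+o(1))Lp$ neighbors in each color, and $d(x,y)\le k$ for all $x,y$.

(ii) For each color and all $A,B\subseteq\Omega$, the number of pairs in $A\times B$ that are edges of this color is $p|A||B|+O(L^{5/4})$.

(iii) Put $\mu(c)=2\lambda/J$, $\mu(c^*)=\eta/J$ and $\mu(\bar d)=\eta$. If $f\in\{c,c^*,\bar d\}$, $x\ne x'$, and $y$ is uniform in $\Omega$, then
$$\E f(x,y)\le\mu(f)\quad\text{and}\quad\E[f(x,y)c(x',y)]\le\mu(f)\mu(c).$$

(iv) For every edge $xu$, at most $\eta Lp$ vertices $y$ are joined to $u$ in the color of $xu$ and satisfy $d(x,y)\ge2$.
\end{lemma}
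\begin{proof}
Apply Lemma \ref{labels} and put $\theta=\lambda g/|R|^2$. Since $\theta\le\lambda\delta$ and $1/g\le\delta$, we may choose $\delta$ so that $\theta\le1$ and $\lambda(\delta+2\theta+1/g)<\eta$. Let $q$ be a large power of $g$, let $\Tr$ be the trace from $\F_q$ to $\F_g$, and put $\langle v,u\rangle=v^gu+vu^g$. We have $\langle w,wt\rangle=w^{g+1}(t+t^g)$, and $t\mapsto t+t^g$ is $g$-to-one onto the kernel of $\Tr$. So for $w\ne0$, the equation $\langle w,u\rangle=z$ has $g$ solutions $u$ if $\Tr(zw^{-g-1})=0$, and none otherwise.

Define a graph $\widetilde\Gamma$ on $\F_q^2$ by joining $x=(v_x,z_x)$ and $y=(v_y,z_y)$ whenever
$$z_x+z_y+\langle v_x,v_y\rangle\in R.$$
This element is the \emph{label} of the edge, and the edge has color $j$ if its label lies in $R_j$. Call the sets $\{v\}\times(z+\F_g)$ \emph{fibers}. The neighbors of a vertex lie in $q$ fibers, each of which contains one neighbor with each label. Independently for every fiber, with probability $\theta$, put one uniformly random point of it into $\Omega$. Let $\Gamma=\widetilde\Gamma[\Omega]$ and $p=|R_1|/q$. Whp $L=(1+o(1))\theta q^2/g$, so $L(Jp)^2\to\lambda$. We show that (i)--(iv) hold whp as $q\to\infty$.

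Let $x,y$ lie in different fibers, and put $w=v_x+v_y$. Common neighbors in $\widetilde\Gamma$ with labels $a,a'$ correspond to solutions $u$ of $\langle w,u\rangle=z_x+z_y+a+a'$. There are none if $w=0$. If $w\ne0$, put
$$\sigma=\Tr(w^{-g-1}),\qquad\tau=\Tr((z_x+z_y)w^{-g-1}).$$
Then there are $g$ such common neighbors if $\tau=(a+a')\sigma$, and none otherwise. Thus $x,y$ have at most $k=g|R|^2$ common neighbors. Likewise, at most $g^2$ fibers contain neighbors of both. Together with Lemma \ref{chern}, this gives (i).

\medskip
(ii) Let $M$ be the adjacency matrix of the edges of $\widetilde\Gamma$ with one given label. It is $q$-regular. The entry $M^2(x,y)$ depends only on $(w,z)=x+y$. It is $q$ at $(0,0)$, it is $g$ if $w\ne0$ and $\Tr(zw^{-g-1})=0$, and it is zero otherwise. Let $\psi$ be a nontrivial additive character of $\F_g$. The eigenvalue of $M^2$ at the character $\psi(\Tr(b_1w+b_2z))$ is
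$$q+q\sum_{w\ne0,\ b_2w^{g+1}\in\F_g}\psi(\Tr(b_1w)).$$
This is zero if $b_2=0\ne b_1$, and at most $g^2q$ if $b_2\ne0$. So all nontrivial eigenvalues of $M$ have absolute value at most $g\sqrt q$. Summing the resulting mixing estimate over the labels in $R_j$ gives (ii).

\medskip
(iii) For any $x,y\in\F_q^2$, define $f(x,y)$ by counting only common neighbors in $\Omega$. If $v_x\ne v_y$, its expectation is at most a bounded function $F_f(\sigma,\tau)$, as follows.
\begin{itemize}
\item For $f=c$, take $\theta$ times the number of pairs $(a,a')$ of equal color with $(a+a')\sigma=\tau$. For every $\sigma$, its average over $\tau$ is $\lambda/J$.
\item For $f=\bar d$, take the indicator of $\tau\in\sigma(R+R)$. Its average over $\tau$ is at most $\delta$.
\item For $f=c^*$ and $\sigma=0$, use $F_c$. If $\sigma\ne0$ and $(a+a')\sigma=\tau$ for a simple pair, then $x,y$ have exactly $2g$ common neighbors in $\widetilde\Gamma$. Given that one is in $\Omega$, another is in $\Omega$ with probability at most $2\theta$. We may thus give simple pairs the extra weight $2\theta$ in $F_c$, and the average over $\tau$ is at most $(\delta+2\theta)\lambda/J$.
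\end{itemize}

Fix $x,x'$ in different fibers, take $y$ uniform in $\F_q^2$, and define $w',\sigma',\tau'$ from $x',y$. We claim that, up to an error $o(1)$ in total variation, $\sigma$ is uniform, and $(\tau,\tau')$ is uniform and independent of $(\sigma,\sigma')$. The first assertion follows from Lemma \ref{weil}. If $v_x\ne v_{x'}$, then $(w'/w)^{g+1}\notin\F_g$ for all but $O(1)$ values of $v_y$. For each remaining value, $(\tau,\tau')$ is exactly uniform as $z_y$ varies. If $v_x=v_{x'}$, then $\sigma=\sigma'$ and $\tau+\tau'=\Tr((z_x+z_{x'})w^{-g-1})$. As $z_x+z_{x'}\notin\F_g$, Lemma \ref{weil} shows that $(\sigma,\tau+\tau')$ is asymptotically uniform. Also $\tau$ is uniform given $w$, which proves the claim. It follows that the average of $F_f(\sigma,\tau)F_c(\sigma',\tau')$ is at most $(\mu(f)/2)\mu(c)+o(1)$.

Let $X$ be the sum of $f(x,y)c(x',y)$ over all $y\in\Omega$ outside the fibers of $x,x'$. Discard those $y$ with $v_y\in\{v_x,v_{x'}\}$, those whose fiber contains a neighbor of $x$ or $x'$, and those adjacent to one of the $O(1)$ fibers containing neighbors of both. This removes $O(q)$ points. For every other $y$, the values $f(x,y)$ and $c(x',y)$ and the event $y\in\Omega$ depend on disjoint sets of fibers. Hence $\E X\le(\mu(f)\mu(c)/2+o(1))\theta q^2/g$. The choice in a fiber affects $X$ by $O(q)$ for the at most $2q$ fibers containing a neighbor of $x$ or $x'$, and by $O(1)$ otherwise. By Lemma \ref{mcd}, whp $X\le\E X+q^{7/4}$ for all $x,x'$. This gives the second inequality of (iii). The first follows in the same way, with $c(x',y)$ replaced by one.

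\medskip
(iv) Fix an edge $xu$ of $\widetilde\Gamma$ between different fibers, with label $a\in R_j$. Let $X$ count those $y\in\Omega$, outside the fiber of $x$ and joined to $u$ in color $j$, that have a common neighbor with $x$ in $\Omega$ outside the fiber of $u$. There are $q|R_j|$ candidates, one for each $v_y$ and each label $a'\in R_j$. A fraction $1/g+o(1)$ of them have $\sigma=0$ or $w=0$, and a fraction at most $\delta$ have $(a,a')$ not simple. Only $O(1)$ lie in a fiber containing a neighbor of $x$. Each of the rest is counted with probability at most $2\theta\cdot\theta/g$. Thus $\E X\le(\delta+2\theta+1/g+o(1))\theta q|R_j|/g$. Only $O(q)$ fibers affect $X$, each by $O(1)$, so (iv) follows from Lemma \ref{mcd}.
\end{proof}

\section{The construction}\label{con}

\subsection{Parameters}

We may assume that $C$ is a positive integer. Choose $h$ so that $2^h\ge10^5CH^2$, where $H=4(h+1)^{200}$. Put $\eps=32^{-h}$, $\kappa=16^hC$ and $\lambda_0=1$. For $i=1,\dots,h$, define
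\begin{equation}\label{par}
k_i=100\cdot2^h\lambda_{i-1},\quad\omega_i=2^{-k_i-2}64^{-h},\quad K_i=56/\omega_i,\quad\lambda_i=5\kappa K_i^2.
\end{equation}
These constants depend on $C$ alone. Next take $\gamma>0$ sufficiently small, and then $\eta>0$ sufficiently small; the requirements appear in Section \ref{books}. Apply Lemma \ref{base} with $\lambda=\kappa K_h^2$ and some large $J\ge2K_h$, and put $k'=2^hk$. Finally, take a large constant $D$, to be specified in Section \ref{ind}.

Let $\Gamma$ be a large graph from Lemma \ref{base}, and let $n\ge3$ be the least integer with $K_h\ln n/n\le Jp$. As $\Gamma$ varies, we obtain infinitely many $n$. Write $\ell=\ln n$ and $N=Cn^3/\ell^2$. Then
$$L=(1+o(1))\kappa n^2/\ell^2,\qquad N/(2^hL)=(1+o(1))\eps n.$$
Let $\Gamma_i$ consist of the first $\lceil JK_i/K_h\rceil$ colors of $\Gamma$, and put $p_i=\lceil JK_i/K_h\rceil p$. Thus
$$K_i\ell/n\le p_i\le2K_i\ell/n,\qquad Lp_i^2\le\lambda_i.$$
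Lastly, set $m_0=\eps n/J$ and $T=\lceil16\ell/\ln(1/(64\gamma))\rceil$, and let
$$\rho_0=\frac{32H\ell}{n},\qquad\rho_1=\frac{16\ell}{\gamma m_0},\qquad\rho_2=\frac{4T}{m_0},\qquad\rho_3=\frac{\sqrt\ell}{n}.$$

\subsection{Stars, cells and edges}

Split a set of $N$ vertices into equal \emph{parts} $V_\alpha$, for $\alpha\in\{0,1\}^h$. For $\alpha\ne\beta$, let $i(\alpha,\beta)$ be the first position at which they differ. A \emph{slot of level $i$} is a triple $s=(\beta,i,u)$ with $\beta\in\{0,1\}^h$ and $u\in\Omega$. Choose the following independently and uniformly at random:
\begin{itemize}
\item a permutation $\pi_{\alpha\beta}$ of $\Omega$ for each ordered pair $\alpha\ne\beta$;
\item a \emph{name} $a_i(x)\in\Omega$ and an index $\iota_i(x)\in[D]$ for each vertex $x$ and each $i\in[h]$;
\item a bit $\xi(x,s)$, a vector $\chi(x,s)\in\{0,1\}^D$, and box numbers $\zeta_1(x,s),\dots,\zeta_T(x,s)\in[m_0/4]$ for each vertex $x$ and each slot $s$.
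\end{itemize}
The \emph{level-$i$ data} of $x$ are $a_i(x)$, $\iota_i(x)$, and its values at the slots of level $i$.

For $x\in V_\alpha$, $\beta\ne\alpha$ and $i=i(\alpha,\beta)$, write $x_\beta=\pi_{\alpha\beta}(a_i(x))$. Let $S(x)$ be the set of all slots $(\beta,i,u)$ with $\beta\ne\alpha$ and $i=i(\alpha,\beta)$ for which $x_\beta$ is adjacent to $\pi_{\beta\alpha}(u)$ in $\Gamma_i$. Put $S(x,y)=S(x)\cap S(y)$. We call $xy$ \emph{opposite} if it is opposite on $S(x,y)$.

The \emph{star} of $s=(\beta,i,u)$ in $V_\alpha$ is $\{x\in V_\alpha:s\in S(x)\}$. Stars with different slots are regarded as different. The color of the edge from $x_\beta$ to $\pi_{\beta\alpha}(u)$ divides the star into at most $J$ \emph{cells}. A \emph{twin class of level $i$} consists of all vertices in one part with a given value of $a_i$. Two vertices are \emph{twins} if they lie in a common twin class. We note two facts.
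\begin{itemize}
\item If $x,y$ lie in the same part and are not twins, then $|S(x,y)|\le k'$.
\item If $x\in V_\alpha$ and $y\in V_\beta$ with $\alpha\ne\beta$, then every slot in $S(x,y)$ has level less than $i(\alpha,\beta)$.
\end{itemize}

We now define the graph $G$. Let $x\in V_\alpha$ and $z\in V_\beta$ with $\alpha\ne\beta$, and put $i=i(\alpha,\beta)$ and $s=(\beta,i,a_i(z))$. Say that $x$ \emph{accepts} $z$ if $s\in S(x)$, $\xi(x,s)=1$, and entry $\iota_i(z)$ of $\chi(x,s)$ is $1$. Note that $s\in S(x)$ exactly when $x_\beta z_\alpha$ is an edge of $\Gamma_i$. We join $x$ and $z$ by a \emph{cross edge} if they accept each other and are opposite.

For $x,y$ in the same part, define their \emph{overlap} to be
$$\sum_{s\in S(x,y)}\xi(x,s)\,\xi(y,s)\,\frac{\chi(x,s)\cdot\chi(y,s)}{D},$$
where the dot product is taken over the integers. Twins are never joined. Other pairs $xy$ in a part become \emph{inner edges} by the following rules, where all coin tosses are independent.
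\begin{description}
\item[Type 0.] If $xy$ is opposite, join it with probability $2^{|S(x,y)|}\rho_0$.
\item[Type 1.] Suppose that $|S(x,y)|\ge2$. For each $s\in S(x,y)$ such that $x,y$ lie in the same cell of $s$ and are opposite on $S(x,y)\setminus\{s\}$, join them with probability $2^{|S(x,y)|-1}\rho_1$.
\item[Type 2.] If $S(x,y)=\{s\}$, the two vertices lie in the same cell of $s$, and $\zeta_t(x,s)=\zeta_t(y,s)$ for some $t$, join them.
\item[Type 3.] If the overlap is at most $2$, join them with probability $\rho_3$.
\end{description}
Every inner edge has overlap at most $2$.

\subsection{Typical properties}

Let $\mathcal F$ consist of the following functions of $y\in\Omega$: all $f(x,y)$ and $f(x,y)c(x',y)$ as in Lemma \ref{base} (iii), and the indicators of the neighborhoods in a single color.

\begin{lemma}\label{typ}
Whp the permutations and names have the following properties.

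\smallskip
(P1) Given the permutations, let $y\in V_\alpha$ have random names. For at most three distinct indices $\beta_j\ne\alpha$ and any $f_j\in\mathcal F$,
$$\E\prod_jf_j(y_{\beta_j})\le2\prod_j\E f_j+L^{-3/4}.$$

(P2) Let $\alpha\ne\alpha'$ and $i(\alpha,\beta)=i(\alpha',\beta)=i$. If $U,U'\subseteq\Omega$ have size at most $t=\lceil\ell^{3/2}\rceil$, then there are at most $10\lambda_it^2$ elements $u$ such that, in $\Gamma_i$, the vertex $\pi_{\beta\alpha}(u)$ has a neighbor in $U$ and $\pi_{\beta\alpha'}(u)$ has a neighbor in $U'$.

(P3) Each twin class has $(1+o(1))\eps n$ vertices. It meets each star or twin class of another level in at most $\ell^2$ vertices.

(P4) Any two stars meet in at most $\ell n$ vertices. The intersection of any three stars is covered by $k$ twin classes and $\ell^3$ further vertices.
\end{lemma}
\begin{proof}
We use Lemma \ref{chern} throughout. For fixed $A,B\subseteq\Omega$ and a random permutation $\pi$, we have $|A\cap\pi^{-1}B|\le1.1|A||B|/L+L^{1/5}$ with probability at least $1-\exp(-cL^{1/5})$, for an absolute constant $c>0$. The family $\mathcal F$ has polynomial size and its members take boundedly many values. Apply this estimate at most twice to their level sets, and use the independence of names of different levels. This gives (P1).

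The count in (P2) is hypergeometric with mean at most $2\lambda_it^2$. So it is too large with probability at most $e^{-t^2}$, while there are only $e^{O(t\ell)}$ choices of $U,U'$. Property (P3) holds because the intersections concerned have mean size $O(\ell)$.

For (P4), first consider stars of one level in one part. Each is a union of twin classes. If two slots have the same first coordinate $\beta$, their stars share at most $k$ classes. Otherwise the number of shared classes is hypergeometric with bounded mean, so whp it is always at most $\ell$. For three slots with different first coordinates, it follows that seven classes are shared with probability $O(\ell^{14}/n^7)$. There are $O(n^6)$ triples, so whp this never happens. Stars of two different levels meet in $O(n)$ vertices, and stars of three different levels meet in at most $\ell^2$ vertices, whp. The remaining case, where exactly two of three stars have the same level, follows from (P3).
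\end{proof}

\section{The graph contains no large book}\label{books}

\begin{lemma}\label{nobook}
Whp every edge of $G$ lies in fewer than $n$ triangles.
\end{lemma}
\begin{proof}
Fix permutations satisfying (P1). We write $O_C(\cdot)$ when the implied constant depends only on $C$. Thus
$$p=O_C\Big(\frac{\ell}{Jn}\Big),\qquad\rho_1=O_C\Big(\frac{J\ell}{\gamma n}\Big),\qquad\rho_2=O_C\Big(\frac{J\ell}{n\ln(1/\gamma)}\Big).$$
Put $\nu=1/\ln(1/\gamma)+\eta/\gamma^2$. We choose $\gamma$ and then $\eta$ so that $\nu$ is sufficiently small in terms of $C$.

No triangle meets three parts. Indeed, at the first position $i$ where the three indices are not all equal, two vertices $x,y$ agree and the third vertex $z\in V_\beta$ differs. Both $x$ and $y$ accept $z$, so both have bit $1$ at the common slot $(\beta,i,a_i(z))$. Then $xy$ is not opposite, and so it is not a cross edge.

An edge therefore has two kinds of common neighbors. For a cross edge, they lie in the part of one end or of the other. For an inner edge, they lie outside or inside its part. We bound each kind by a count which, given the data of one or two vertices, is a sum of independent indicators. We shall show that each such sum has mean at most $n/10$. By Lemma \ref{chern}, whp all of these polynomially many sums are less than $n/3$, which suffices.

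\medskip
\emph{Cross edges.} Let $xz$ be a cross edge with $x\in V_\alpha$, and let $s=(\beta,i,a_i(z))$. A common neighbor $y\in V_\alpha$ has $s\in S(x,y)$ and $\xi(x,s)=\xi(y,s)=1$. So $xy$ is of Type 3, or of Type 1 or 2 for the slot $s$. We count such $y$ for fixed $x$ and $s$.

A vertex $y$ lies in the star of $s$ with probability at most $2p_h$, and in the cell of $x$ with probability at most $2p$. For Type 1 it must also satisfy $d(x_\beta,y_\beta)\ge2$, or $\bar d(x_{\beta'},y_{\beta'})=1$ for some $\beta'\ne\beta$. By Lemma \ref{base} (iii), (iv) and (P1), it lies in the cell and satisfies this condition with probability $O_C(\eta p)$. Given the names, the three rules apply with probabilities at most $\rho_3$, $\rho_2$ and $\rho_1$, respectively. The mean is therefore at most
$$N\big(2p_h\rho_3+2p\rho_2+O_C(\eta p\rho_1)\big)=O_C(\nu n)+o(n).$$

\emph{Inner edges, other parts.} If $x,x'$ have overlap at most $2$, then the expected number of vertices accepted by both is at most $2N/(2^hL)\le3\eps n$.

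\medskip
\emph{Inner edges, the same part.} Fix the data of non-twins $x,x'\in V_\alpha$. Let $y\in V_\alpha$, and put $M(x,y)=\sum_{\beta\ne\alpha}c(x_\beta,y_\beta)$. Let $M^*(x,y)=M(x,y)$ if $x,y$ are non-twins with $|S(x,y)|\ge2$, and let $M^*(x,y)=0$ otherwise. Given the names of $y$, the probability that $xy$ is an edge is at most
$$P(x,y)=\rho_0+\rho_3+\rho_2M(x,y)+\rho_1M^*(x,y).$$
Moreover,
$$M^*(x,y)\le\sum_\beta c^*(x_\beta,y_\beta)+\sum_{\beta\ne\beta'}c(x_\beta,y_\beta)\,\bar d(x_{\beta'},y_{\beta'}).$$
Expand the products below and group the factors that have the same index $\beta$. Since $x_\beta\ne x'_\beta$ for every $\beta$, Lemma \ref{base} (iii) and (P1) give
\begin{align*}
\E M(x,y)&=O_C(1/J),&\E[M(x,y)M(x',y)]&=O_C(1/J^2),\\
\E M^*(x,y)&=O_C(\eta/J),&\E[M^*(x,y)M(x',y)]&=O_C(\eta/J^2).
\end{align*}
The same holds with $x,x'$ interchanged. As $M^*\le M$, we obtain
$$\E[P(x,y)P(x',y)]\le(\rho_0+\rho_3)^2+O_C(\nu\ell^2/n^2).$$
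If $S(y)$ is disjoint from $S(x,x')$, then the edges $xy$ and $x'y$ depend on disjoint sets of slots and coins. They are then independent given the names. Such vertices $y$ contribute at most
$$2^{-h}N(\rho_0+\rho_3)^2+O_C(\nu n)\le n/50+O_C(\nu n).$$

It remains to consider the $y$ whose set $S(y)$ meets $S(x,x')$, an event of probability $O(\ell/n)$. Whp, for every pair of non-twins $x,x'$, there are at most six pairs $(s,t)$ with $s\in S(x,x')$ and $\zeta_t(x,s)=\zeta_t(x',s)$. Indeed, seven coincidences have probability $O(\ell^7/n^7)$, and $N^2\le n^6$. Assume this for our $x,x'$. Given its names, $y$ is joined to both through the same slot and the same $t$ with probability $O(1/n)$. It is joined to both in any other way with probability $O(\ell^2/n^2)$. These $y$ contribute $O(N\ell/n^2)=o(n)$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{ind}

It remains to show that whp $G$ has no independent set of size $n$. A star is \emph{rich} for a set $I$ if it contains at least $n/\ell^2$ vertices of $I$. We call $I$ \emph{clean} if each twin class contains at most $n/\ell^3$ of its vertices and each of its vertices lies in at most one rich star. A clean set is \emph{tame} if every star contains at most $\eps n$ of its vertices. Both properties pass to subsets, and depend only on the permutations and the names.

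In Lemmas \ref{small}--\ref{open}, we condition on permutations and names satisfying (P2)--(P4). We often use that there are at most $N^m\le e^{3m\ell}$ sets of size $m$.

\subsection{Passing to a clean set}

\begin{lemma}\label{small}
There is a constant $\Lambda$, independent of $D$, such that whp the following holds. Let $Y\subseteq V_\alpha$ be a union of at most $\ell^9$ sets, each a twin class or an intersection of two stars. Let $I\subseteq Y$ have size $m\ge n/\ell^{1/10}$, and put $t=\Lambda\ln(e|Y|/m)$. If every twin class contains at most $m/t^4$ vertices of $I$, then $I$ is not independent.
\end{lemma}
\begin{proof}
Fix $Y$ and $I$. By (P3) and (P4), we have $\Lambda\le t=O(\ln\ell)$. Call a star \emph{heavy} if it contains at least $m/t$ vertices of $I$. A heavy star contains at least $m^2/(2t^2)$ ordered non-twin pairs from $I$, and each such pair lies in at most $k'$ stars. So there are at most $2k't^2$ heavy stars. By (P4), the number of ordered pairs from $I$ lying in three heavy stars is at most
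$$(2k't^2)^3(km/t^4+\ell^3)^2\le m^2/4,$$
provided $\Lambda$ is large. At most $hm^2/t^4\le m^2/4$ ordered pairs are twins. Thus the set $W$ of non-twin pairs lying in at most two heavy stars has size at least $m^2/4$.

Apply Lemma \ref{bits} with $b=k'$ and $\Delta=m/t$, letting $S_e$ consist of the common slots of $e$ whose stars are not heavy. For large $\Lambda$, the failure probability is at most $\exp(-mt/(4^{k'+2}k'))\le(e|Y|/m)^{-2m}$. Otherwise at least $2^{-k'-3}m^2$ non-twin pairs have overlap at most $2$. The probability that none becomes an edge of Type 3 is at most $\exp(-2^{-k'-3}m^2\rho_3)\le(e|Y|/m)^{-2m}$. There are at most $(e|Y|/m)^m$ choices of $I$ and $\exp(O(\ell^{10}))$ choices of $Y$, so a union bound completes the proof.
\end{proof}

Choose $j_0\ge2$ so that $\ln(e2^{j+2}j^2)\le j$ and $2^{-j}\le\eps/(\Lambda^4j^6)$ for all $j\ge j_0$. Put $\delta=2^{-j_0}$, and fix $D\ge2k'\ln(1/\delta)$.

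\begin{lemma}\label{antip}
Whp no independent set has at least $\delta n$ vertices in each of two distinct twin classes of the same level in the same part.
\end{lemma}
\begin{proof}
Let $Z,Z'$ be such classes, of level $i$, and let $S_0$ be the set of their common slots of level $i$. The \emph{pattern} of $x$ is $(\chi(x,s))_{s\in S_0}\in\{0,1\}^M$, where $M=|S_0|D\le k'D$. By Lemma \ref{chern}, whp, for all $Z,Z'$, every pattern occurs at most $2\eps n2^{-M}$ times in each class. Condition on such vectors $\chi$.

Suppose that $I$ has at least $\delta n$ vertices in each of $Z,Z'$. In each of $I\cap Z$ and $I\cap Z'$, at least $\delta2^M$ patterns occur at least $\delta n2^{-M-1}$ times. Lemma \ref{mcd}, applied to the distance from a set, shows that any two subsets of $\{0,1\}^M$ of density at least $\delta$ are within Hamming distance $\sqrt{2M\ln(1/\delta)}\le D$. Apply this to the frequent patterns in $I\cap Z$ and the complements of those in $I\cap Z'$. We obtain sets $A\subseteq I\cap Z$ and $A'\subseteq I\cap Z'$ of size $m=\delta n2^{-k'D-1}$ such that $S_0$ contributes at most $1$ to the overlap of every pair in $A\times A'$.

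Fix any two sets $A\subseteq Z$ and $A'\subseteq Z'$ of size $m$ with this property. By (P3), at least $m^2/2$ pairs in $A\times A'$ are non-twins. Apply Lemma \ref{bits} to these pairs and their common slots of levels other than $i$, with $\Delta=\ell^2$. Except with probability $\exp(-\omega(n))$, at least $2^{-k'-2}m^2$ of them have overlap at most $1$. Except with a further probability $\exp(-\omega(n))$, one of these becomes an edge of Type 3. There are only $2^{O(n)}$ choices of $Z,Z',A,A'$.
\end{proof}

\begin{lemma}\label{clean}
Whp every independent set of size $n$ has a clean subset of size $n/2$.
\end{lemma}
\begin{proof}
Assume the conclusions of Lemmas \ref{small} and \ref{antip}, and let $I$ be independent of size $n$. Fix a part and a level, and consider its twin classes $Z$ with $|I\cap Z|>n/\ell^3$. At most one has $|I\cap Z|>\delta n$. For $j_0\le j\le3\log_2\ell$, let $Y_j$ be the union of those with $2^{-j-1}n<|I\cap Z|\le2^{-j}n$. There are at most $2^{j+1}$ of them.

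We claim that $|I\cap Y_j|<\eps n/j^2$. Otherwise, apply Lemma \ref{small} to $I\cap Y_j$. Since $|Y_j|\le2^{j+2}\eps n$, we have $t\le\Lambda j$. A twin class of the chosen level contains at most $2^{-j}n\le m/t^4$ vertices of this set. By (P3), a twin class of another level contains at most $2\ell^5$. This contradicts Lemma \ref{small}. So we may delete at most $3\eps n$ vertices for each part and level, and obtain a set $I'$ with at most $n/\ell^3$ vertices in every twin class.

Counting non-twin pairs as before, we see that at most $2k'\ell^4$ stars are rich for $I'$. The vertices of $I'$ that lie in two rich stars are thus covered by at most $\ell^9$ intersections of two stars. By Lemma \ref{small}, each part contains fewer than $\eps n$ of them. Deleting these leaves a clean set, and we have deleted at most $2^h(3h+1)\eps n\le n/2$ vertices in total.
\end{proof}

\subsection{Independent sets in one part}

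\begin{lemma}\label{star}
Whp every clean independent set is tame.
\end{lemma}
\begin{proof}
A star has at most $J$ cells. So it suffices to show that a fixed clean set $I$ of size $m=m_0$, contained in a cell of a slot $s$, is independent with probability at most $2e^{-4m\ell}$. The star of $s$ is rich for $I$, so no other star is. Call a pair $xy$ in $I$ \emph{bad} if $S(x,y)\ne\{s\}$.

Suppose first that there are at least $\gamma m^2$ bad pairs. Only $o(m^2)$ pairs are twins, so the set $W$ of bad non-twin pairs has size at least $\gamma m^2/2$. Apply Lemma \ref{bits} with $S_{xy}=S(x,y)\setminus\{s\}$ and $\Delta=n/\ell^2$. Except with probability $\exp(-\omega(n\ell))$, the coins of Type 1 for $s$ inside $I$ have total probability at least $\rho_1\gamma m^2/4=4m\ell$. They all fail with probability at most $e^{-4m\ell}$.

Now suppose that there are fewer than $\gamma m^2$ bad pairs. Then $I$ has a subset of size $m/2$ in which every vertex has at most $4\gamma m$ bad partners. If this subset spans no edge of Type 2, then for each $t\in[T]$, any two of its vertices with the same box number $\zeta_t(\cdot,s)$ form a bad pair. By Lemma \ref{box}, this has probability at most $(64\gamma)^{Tm/4}\le e^{-4m\ell}$.
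\end{proof}

\begin{lemma}\label{part}
Whp every tame independent set has fewer than $n/H$ vertices in each part.
\end{lemma}
\begin{proof}
Fix a tame set $I$ of size $m=n/H$ in one part. At most $\eps nm\le m^2/4$ ordered pairs lie in a common rich star, and $o(m^2)$ pairs are twins. Hence at least $m^2/4$ unordered pairs are of neither kind. Apply Lemma \ref{bits} to them, with $S_{xy}=S(x,y)$ and $\Delta=n/\ell^2$. Except with probability $\exp(-\omega(n\ell))$, the coins of Type 0 inside $I$ have total probability at least $\rho_0m^2/8=4m\ell$. A union bound over $I$ finishes the proof.
\end{proof}

\subsection{Edges between the parts}

We first show that tame sets in different parts span many opposite pairs. It is essential that the constant $\omega_j$ below does not depend on $k$.

\begin{lemma}\label{open}
Whp the following holds. If $A\subseteq V_\alpha$ and $A'\subseteq V_{\alpha'}$ are tame sets of size $m=n/8^h$, where $\alpha\ne\alpha'$ and $j=i(\alpha,\alpha')$, then at least $\omega_jn^2$ pairs in $A\times A'$ are opposite.
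\end{lemma}
\begin{proof}
Fix $A,A'$. For a slot $s$, let $n_s$ and $n'_s$ count the vertices $x$ in $A$ and in $A'$ with $s\in S(x)$. Call $s$ \emph{light} if both numbers are less than $n/\ell^2$. By tameness, at most $2\eps nm\le m^2/10$ pairs in $A\times A'$ have a common slot that is not light.

Fix $\beta$ with $i(\alpha,\beta)=i(\alpha',\beta)=i$, so that $i<j$. Sample $t=\lceil\ell^{3/2}\rceil$ vertices from each of $A$ and $A'$, independently with repetition. For a light slot $s$ we have $tn_s,tn'_s\le m$. Thus both samples contain a vertex $x$ with $s\in S(x)$ with probability at least $t^2n_sn'_s/(4m^2)$. By (P2), this can happen for at most $10\lambda_it^2$ slots $(\beta,i,u)$. Taking expectations, we find that $\sum n_sn'_s\le40\lambda_im^2$, where the sum is over the light slots $(\beta,i,u)$.

Summing over $\beta$ and using (\ref{par}), a pair in $A\times A'$ has on average at most $0.4k_j$ light common slots. Hence at least $m^2/2$ pairs have at most $k_j$ common slots, all of them light. By Lemma \ref{bits} with $b=k_j$ and $\Delta=n/\ell^2$, at least $2^{-k_j-2}m^2=\omega_jn^2$ of them are opposite, except with probability $\exp(-\omega(n\ell))$. There are only $\exp(O(n\ell))$ choices of $A,A'$.
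\end{proof}

From now on, only the permutations are fixed, and the names are random again. Put $\delta_0=n^{-1/5}$.

\begin{lemma}\label{mix}
Let $x\in V_\alpha$ and $z\in V_\beta$, where $i(\alpha,\beta)=i$. Let $U$ and $U'$ be events of probability at least $\delta_0$, determined by the level-$i$ data of $x$ and of $z$, respectively. Given $U$ and $U'$, the vertices $x,z$ accept each other with probability at least $p_i/32$.
\end{lemma}
\begin{proof}
Let $E$ be the indicator that $x_\beta z_\alpha$ is an edge of $\Gamma_i$. For $s=(\beta,i,a_i(z))$, let $\phi$ be the product of $\xi(x,s)$ and entry $\iota_i(z)$ of $\chi(x,s)$. Define $\phi'$ symmetrically. The two vertices accept each other exactly when $E\phi\phi'=1$.

Fix $a_i(x)$ and $\iota_i(x)$. The expectation of $1_{U'}E\phi'(\phi-1/4)$ over the data of $z$ has the form $L^{-1}\sum_uX_u$, where $u$ runs over the $O(\sqrt L)$ values of $a_i(z)$ with $E=1$. Each $X_u$ depends only on the values of $x$ at the slot $(\beta,i,u)$, has mean zero, and satisfies $|X_u|\le1$. The $X_u$ are independent, so this expression has $L^2$-norm $O(L^{-3/4})$. Therefore
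$$\E[1_U1_{U'}E\phi\phi']=\tfrac14\E[1_U1_{U'}E\phi']+O(L^{-3/4}).$$
The symmetric argument replaces $\phi'$ by $1/4$. Lemma \ref{base} (ii), which extends by linearity to weights in $[0,1]$, now gives
$$\E[1_U1_{U'}E\phi\phi']=\tfrac1{16}p_i\Pr(U)\Pr(U')+O(L^{-3/4}).$$
The main term is at least $n^{-7/5}$, while the error is $n^{-3/2+o(1)}$.
\end{proof}

Let $P,Q$ be sets of $m\le n$ vertices each, such that $i(\alpha,\beta)=i$ whenever $V_\alpha$ meets $P$ and $V_\beta$ meets $Q$. Call $(P,Q)$ \emph{open} if any subsets $P'\subseteq P$ and $Q'\subseteq Q$ of size at least $m/2$ span at least $\omega_in^2$ opposite pairs. This event is determined by the data of levels less than $i$. The next proof uses the exposure method of Kleitman and Winston \cite{kw}.

\begin{lemma}\label{node}
Condition on data of levels less than $i$ for which $(P,Q)$ is open. Then the probability that $G$ has no edge between $P$ and $Q$ is at most $n^{-m/21}$.
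\end{lemma}
\begin{proof}
We expose the level-$i$ data of vertices of $P$ one at a time. For $z\in Q$, let $U_z$ be the set of values of its level-$i$ data that would give it no edge to an exposed vertex. Call $z$ \emph{settled} if $\Pr(U_z)<\delta_0$. We stop once $m/2$ vertices of $P$ are exposed or at least $m/2$ vertices of $Q$ are settled.

At each step, openness provides an unexposed $x\in P$ that is opposite to at least $\omega_in^2/m\ge\omega_in$ unsettled vertices. Expose $x$. For each of these vertices $z$, Lemma \ref{mix} shows that, with probability at least $1-\delta_0$, the value $\Pr(U_z)$ is multiplied by at most $1-p_i/32$. Call the step a \emph{success} if this happens for at least half of them. By Markov's inequality, a step fails with conditional probability at most $2\delta_0$.

A vertex $z$ becomes settled after at most $32\ln(1/\delta_0)/p_i+1\le7n/K_i$ such reductions. So the number of successes is at most
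$$\frac{7mn/K_i}{\omega_in/2}=\frac m4.$$
If the process lasts $m/2$ steps, then at least $m/4$ of them fail. This has probability at most $2^{m/2}(2\delta_0)^{m/4}$. Otherwise at least $m/2$ vertices of $Q$ are settled. Exposing their data, we find no edge with probability at most $\delta_0^{m/2}$. The sum of these two bounds is at most $n^{-m/21}$ for large $n$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Fix a set $I$ of size $n/2$ with at most $n/H$ vertices in each part. For a binary word $v$ of length less than $h$, let $I_{v0}$ and $I_{v1}$ consist of the vertices of $I$ whose part has an index beginning with $v0$ and $v1$, respectively. Put $m_v=\min\{|I_{v0}|,|I_{v1}|\}$, and call $v$ \emph{large} if $m_v\ge n/2^h$.

\begin{claim}\label{tree}
The sum of $m_v$ over all large $v$ is at least $49n$.
\end{claim}
\begin{proof}
At each $v$, mark a child that attains the minimum. Then $\sum_vm_v$ counts each vertex of $I$ once for every marked child on the path to its part. At most $(h+1)^{200}=H/4$ paths contain $200$ or fewer marked children, and their parts hold at most $n/4$ vertices of $I$. Thus $\sum_vm_v\ge50n$. The words that are not large contribute at most $n$.
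\end{proof}

For each large $v$, fix subsets $P_v\subseteq I_{v0}$ and $Q_v\subseteq I_{v1}$ of size $m_v$. Let $\mathcal E_I$ be the event that every pair $(P_v,Q_v)$ is open and spans no edge. Expose the data level by level. Different words of the same length involve disjoint sets of vertices, so Lemma \ref{node} and Claim \ref{tree} give
$$\Pr(\mathcal E_I)\le n^{-49n/21}\le n^{-2n}.$$
There are at most $n^{3n/2}$ choices of $I$. Hence whp no event $\mathcal E_I$ occurs.

Choose an outcome in which no $\mathcal E_I$ occurs and the conclusions of Lemmas \ref{nobook} and \ref{clean}--\ref{open} hold. Suppose that $G$ has an independent set of size $n$. By Lemmas \ref{clean}, \ref{star} and \ref{part}, it has a tame subset $I$ of size $n/2$ with at most $n/H$ vertices in each part. For large $v$, any set of $m_v/2$ vertices meets some part in at least $n/2^{2h+1}\ge n/8^h$ vertices. So every $(P_v,Q_v)$ is open by Lemma \ref{open}, and $\mathcal E_I$ occurs. This is a contradiction.

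Thus $G$ has no independent set of size $n$, and it contains no $B_n$ by Lemma \ref{nobook}. Its complement shows that $r(K_n,B_n)>Cn^3/\ln^2n$.\hfill$\Box$

\section{Concluding remarks}\label{clu}

Our proof gives an infinite sequence of $n$, rather than all large $n$, because the field in Lemma \ref{base} must contain a prescribed subfield. A version of that lemma with $L$ in every range $[M,2M]$, or in ranges of any ratio bounded independently of the parameters, would show that $r(K_n,B_n)\ln^2n/n^3$ tends to infinity.

The constants in (\ref{par}) grow like a tower, so the gain we obtain over the random bound grows very slowly. It remains open whether $r(K_n,B_n)\ge n^3/(\ln n)^{2-c}$ holds for some $c>0$ and infinitely many $n$, and whether the exponent $3/2$ in Theorem \ref{t-sud} can be improved.

\end{document}
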